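\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{Quasi-linear systems of singular SPDEs\\ in the full subcritical regime}
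\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove local well-posedness, with local counterterms, for quasi-linear parabolic systems driven by a noise of regularity $\alpha_0-2$. The dimension and the number of components are arbitrary, and $\alpha_0$ is any positive number above the threshold of variance blowup. The noise need not be Gaussian. This gives a quasi-linear counterpart, for function-valued solutions, of the general convergence theorem of Regularity Structures. The proof works directly with the two symmetries behind the post-Lie algebra of multi-indices: translation of space-time and shift of the unknown.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For semi-linear singular stochastic partial differential equations (SPDEs), the theory of Regularity Structures \cite{reg,BHZ,CH,BCCH,HS} turns a subcritical equation into a finite list of local counterterms that make the mollified equations converge. Local expansions are recentered there by a Hopf algebra of decorated trees. A second Hopf algebra of this kind, based on multi-indices, was constructed in \cite{LOT}. Bruned and Katsetsiadis \cite{BK} showed that both are enveloping algebras of post-Lie algebras, built from the same two families of derivations. The $\partial_i$ translate space-time and the $D^{(n)}$ add a polynomial to the unknown.

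Multi-indices were designed for the quasi-linear equation $\partial_t u=a(u)\Delta u+\xi$. Since the two algebraic structures match, one expects the semi-linear convergence theorem to have a quasi-linear counterpart. In this paper, we prove it for the systems
\begin{equation}\label{eq:main}
\partial_t u=A^{ij}(u)\partial_i\partial_j u+B^{ij}(u)(\partial_i u,\partial_j u)+g^0(u)+g^i(u)\partial_i u+\sigma(u)\xi .
\end{equation}
Here $u:\R_+\times\T^d\to\R^m$, the noise $\xi$ has finitely many components, and $i,j$ are summed over $1,\dots,d$. All coefficients are smooth and $B^{ij}(u)$ is bilinear. We assume Petrovsky parabolicity: $A$ takes values in the open set $\cP$ of tuples $c=(c^{ij})$ of $m\times m$ matrices such that the eigenvalues of $c^{ij}p_ip_j$ have positive real part for every $p\in\R^d\setminus\{0\}$. We write $cD^2=c^{ij}\partial_i\partial_j$.

Let us recall what is known when $\xi$ has regularity $\alpha_0-2$. The first results \cite{OW,FG,BDH} treat scalar equations with $\alpha_0>2/3$. Gerencs\'er and Hairer \cite{GH} gave a general construction, whose counterterms may however be non-local functionals of the solution. Locality was then proved for scalar equations in one space dimension, first for space-time white noise \cite{Ger} and later for rougher noises by means of the chain rule \cite{BGN,BD}; see the survey \cite{Bru}. Another construction in the full subcritical regime is given in \cite{BHK}, where locality holds under an additional assumption. For the scalar equation with additive noise, multi-indices have produced a priori bounds \cite{OSSW} and the construction of the model \cite{LOTT,Tem}. They do not lend themselves to the usual fixed point argument \cite{BHLZ}, and the solution theory based on them in \cite{BOS} concerns the semi-linear $\Phi^4$ equation. To our knowledge, convergence with local counterterms in the full subcritical regime was open for systems, and also for scalar equations with a general diffusion matrix.

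Our assumption on the noise says that its small scales decorrelate over small distances. We use the parabolic scaling $\lambda\cdot(t,x)=(\lambda^2t,\lambda x)$ and the distance $|(t,x)|=|t|^{1/2}\vee\max_i|x_i|$, with open balls $Q_r(z)$ and $Q_r=Q_r(0)$. In the degree $|\gamma|$ of a monomial $z^\gamma$, time counts twice. We set $\varphi^\lambda_z=\lambda^{-d-2}\varphi(\lambda^{-1}\cdot(\,\cdot-z))$.

Fix $d_*\in\{d,d+2\}$. A family of random fields on $\R\times\T^d$ has \emph{range} $r$ if its restrictions to two open sets at distance greater than $r$ are independent. The distance meant here is the parabolic one if $d_*=d+2$. If $d_*=d$, it is the distance between the spatial projections, which allows for noises that are constant in time.

\begin{assumption}\label{ass:noise}
There are $\alpha_0\in(0,1]$ and jointly stationary decompositions $\xi=\xi_n+\zeta_n$, $n\ge0$, such that $\xi_n$ is centred, $(\xi_{n'})_{n'\ge n}$ has range $2^{-n}$ and $\zeta_n$ is smooth. For all $q<\infty$ and all $\gamma$,
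\[
\|\xi(\varphi^\lambda_0)\|_{L^q}\lesssim\lambda^{\alpha_0-2}\|\varphi\|_{C^2},\qquad
\|\partial^\gamma\zeta_n(0)\|_{L^q}\lesssim2^{n(2-\alpha_0+|\gamma|)},
\]
uniformly in $n$, in $\lambda\in(0,1]$ and in $\varphi$ supported in $Q_1$.
\end{assumption}

A mollifier is a function $\varrho\in C_c^\infty(Q_1)$ of integral one, and we set $\xi^\eps=\varrho^\eps_0*\xi$. The norm of $C^\eta(\T^d)$ is denoted by $\|\cdot\|_\eta$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\xi$ satisfy Assumption~\ref{ass:noise} with $\alpha_0>1-d_*/4$, and let $\eta\in(0,\alpha_0)$. For every mollifier there are deterministic smooth functions $b^0_\eps:\R^m\to\R^m$ and $b^1_\eps,\dots,b^d_\eps:\R^m\to\R^{m\times m}$ with the following property. Let $u_0^\eps$ be smooth, with $u_0^\eps\to u_0$ in $C^\eta(\T^d)$, and let $u^\eps$ be the maximal classical solution of
\begin{equation}\label{eq:ren}
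\partial_t u=A(u)D^2u+B^{ij}(u)(\partial_iu,\partial_ju)+(g^0+b^0_\eps)(u)+(g^i+b^i_\eps)(u)\partial_iu+\sigma(u)\xi^\eps
\end{equation}
started from $u_0^\eps$. Then there are a random time $T_*\in(0,\infty]$ and a random $u\in C([0,T_*),C^\eta)$, unbounded if $T_*<\infty$, such that:
\begin{enumerate}
\item For $T>0$ and $H>\|u_0\|_\eta$, let $\tau=T\wedge\inf\{t:\|u(t)\|_\eta\ge H\}$. Then $u^\eps$ exists on $[0,\tau]$ with probability tending to one, and $\sup_{t\le\tau}\|u^\eps(t)-u(t)\|_\eta\to0$ in probability.
\item The limit depends neither on the mollifier nor on the approximation of $u_0$.
\item Almost surely, for every test function $\varphi$ and locally uniformly in $z\in(0,T_*)\times\T^d$,
\[
\big(\partial_tu-A(u(z))D^2u-\sigma(u(z))\xi\big)(\varphi_z^\lambda)=O(\lambda^{2\eta-2})\qquad(\lambda\to0).
\]
\end{enumerate}
\end{theorem}

The condition $\alpha_0>0$ is subcriticality. The condition $\alpha_0>1-d_*/4$ is void for space-time noises in dimension $d\ge2$. It is already present in the semi-linear theory, since variances diverge beyond it \cite{Hai25,GHs}. For $\eta>\alpha_0/2$, the error in the third statement is of higher order than the noise, so the counterterms do not make the limit degenerate.

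The theorem covers space-time white noise for $d=1$ and spatial white noise for $d=2,3$: take $\alpha_0=2-d_*/2$ and $\zeta_n=0$. It also covers $\xi=\mathsf{k}*W$, where $W$ is a space-time or spatial white noise and $\mathsf{k}$ is a compactly supported distribution such that
\[
|\partial^\gamma \mathsf{k}(z)|\lesssim|z|^{\alpha_0-2-d_*/2-|\gamma|}\quad(z\ne0),\qquad|\hat{\mathsf{k}}|\lesssim(1+|\cdot|)^{2-\alpha_0-d_*/2}.
\]
In that case $\xi_n$ is obtained by cutting off $\mathsf{k}$ smoothly at distance $2^{-n-1}$.

The central idea is to attach to each scale $2^{-n}$ an effective equation $\partial_tu=G_n[u]$, which every solution of \eqref{eq:ren} satisfies up to an error of very high order. We describe $G_n$ by its formal Taylor series $G_n^a[v]$ around each constant $a\in\R^m$, where $v=u-a$. Only constant-coefficient kernels appear in these series. They are stationary, and they are tied together by the relation
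\[
\partial_aG_n^a[v]\,e=D_vG_n^a[v]\,e,\qquad e\in\R^m .
\]
These two properties express covariance under the derivations $\partial_i$ and $D^{(0)}$ of \cite{LOT,BK}. The second one makes the counterterms local. It also allows us to freeze the diffusion matrix anew at each scale, which removes the critical character of the term $(A(u)-A(a))D^2u$. We need neither the Hopf algebra nor models, and we quote no result from the theory of singular SPDEs.

Several ingredients come from earlier work. Scale-by-scale effective equations were introduced for semi-linear SPDEs by Kupiainen \cite{Kup} and Duch \cite{Duch}; see \cite{CF} for non-polynomial equations and \cite{DGR} for their use in a priori bounds. Kernels with a frozen coefficient are used in \cite{OW,FG,GH}. The role of shift covariance, and the strategy of estimating smooth solutions directly, are taken from \cite{OSSW,LOT}. Finite range of dependence is a classical tool in renormalisation and homogenisation \cite{BGM,AKM}. Treating a rescaled difference of noises as a new noise is also a known device; compare \cite{CCHS}.

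The paper is organised as follows. In Section~\ref{sec:forms}, we introduce local forms and show that coarse-graining contracts them, up to finitely many coefficients. In Section~\ref{sec:flat}, we define the passage from one scale to the next. In Section~\ref{sec:ren}, we choose the counterterms and prove the stochastic estimates, Theorem~\ref{thm:stoch}. In Section~\ref{sec:apriori}, we show that smooth solutions obey the effective equations, and we deduce an a priori bound. In Section~\ref{sec:conv}, we apply this bound to a difference quotient of two solutions and prove Theorem~\ref{thm:main}.

\section{Local forms}\label{sec:forms}

We fix an irrational number $\alpha$ and numbers $\beta,\kappa$ with
\[
\eta<\beta<\alpha<\alpha_0,\qquad \beta\le2\eta,\qquad\alpha>1-d_*/4,\qquad0<\kappa<\alpha\wedge(\alpha_0-\alpha).
\]
Fields on $\R\times\T^d$ are viewed as periodic fields on $\R^{1+d}$. Let $H^{\pm2}$ be the Sobolev spaces with Fourier weights $(1+|\omega|+|p|^2)^{\pm1}$, and set
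\[
\|f\|_{-,z}=\sup\{|f(\varphi)|:\varphi\in C_c^\infty(Q_1(z)),\ \|\varphi\|_{H^2}\le1\},\qquad S_nf(z)=4^{-n}f(2^{-n}\cdot z).
\]
We also fix a smooth partition of unity $\pi_y=\pi_0(\cdot-y)$, $y\in\Z^{1+d}$, with $\pi_0$ supported in $Q_1$.

\begin{definition}
A \emph{regular noise} is a smooth field $\xi$ with jointly stationary smooth decompositions $\xi=\xi_n+\zeta_n$ such that $\xi_n$ is centred, $\xi_n=0$ for $n\ge n_0$, the family $(\xi_{n'})_{n'\ge n}$ has range $3\cdot2^{-n}$, and
\begin{equation}\label{eq:regnoise}
\Big\|\,\|S_n\xi_n\|_{-,0}+\|S_n\zeta_n\|_{C^1(Q_1)}\Big\|_{L^q}\le N_q2^{-n\alpha}\qquad(n\ge0,\ q<\infty).
\end{equation}
\end{definition}

For $\xi$ as in Assumption~\ref{ass:noise}, we decompose $\xi^\eps$ by setting $\xi^\eps_n=\varrho_0^\eps*\xi_n$ if $2^{-n}\ge\eps$ and $\xi^\eps_n=0$ otherwise.

\begin{lemma}\label{lem:noise}
Let $\xi^\eps$ and $\bar\xi^{\bar\eps}$ be obtained from two mollifiers, and let $(\eps\vee\bar\eps)^\kappa\le h\le1$. Then $(\xi^\eps,\bar\xi^{\bar\eps},h^{-1}(\xi^\eps-\bar\xi^{\bar\eps}))$ is a regular noise, with constants $N_q$ independent of $\eps,\bar\eps,h$.
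\end{lemma}

\begin{proof}
Only \eqref{eq:regnoise} needs an argument. By Kolmogorov's criterion and Sobolev embedding, the norms of $S_n\xi_n$ in the parabolic space $C^{\alpha-2}(Q_3)$ and of $S_n\zeta_n$ in $C^2(Q_3)$ are $O(2^{-n\alpha_0})$ in every $L^q$. Moreover $\|\partial^\gamma\xi^\eps(0)\|_{L^q}\lesssim\eps^{\alpha_0-2-|\gamma|}$. Hence $\xi^\eps$ and $\bar\xi^{\bar\eps}$ satisfy \eqref{eq:regnoise} with $\alpha_0$ in place of $\alpha$.

Suppose $\bar\eps\le\eps$. If $2^{-n}<\eps$, the bound for the difference follows from $2^{-n\alpha_0}\le\eps^\kappa2^{-n\alpha}$. If $2^{-n}\ge\eps$, the difference of the two rescaled mollifications has norm $O((2^n\eps)^\kappa)$ from $C^{\alpha-2}$ to $C^{\alpha-\kappa-2}\subset H^{-2}_{\rm loc}$, and also from $C^2$ to $C^1$. This gives the same bound.
\end{proof}

Until the end of Section~\ref{sec:apriori}, $\xi$ is a regular noise and estimates are uniform over $a$ in a given ball of $\R^m$. Constants may depend on the $N_q$, on bounds for finitely many derivatives of the coefficients near that ball, and on a compact subset of $\cP$ containing the values of $A$ there. They do not depend on $n$. Unless we say otherwise, they do not depend on $n_0$.

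For $c\in\cP$, let $P^c$ be the fundamental solution of $\partial_t-cD^2$, with Fourier transform $(\mathrm{i}\omega+c^{ij}p_ip_j)^{-1}$. It vanishes for $t<0$, is smooth in $(c,z)$ for $z\neq0$, is homogeneous of degree $-d$ and obeys Gaussian bounds \cite{Eid}. Fix a scalar $\chi\in C_c^\infty(Q_1)$ equal to $1$ near $0$, and scalar $\psi_\gamma\in C_c^\infty(Q_1)$ with $\int z^{\gamma'}\psi_\gamma=\delta_{\gamma\gamma'}$ for $|\gamma|,|\gamma'|\le2$. Set $\psi=\psi_0$ and
\[
K^c=\chi P^c-\sum_{|\gamma|\le2}\psi_\gamma\int z^\gamma\chi(z)P^c(z)\,dz .
\]
Since $K^c-P^c$ is smooth, there is a matrix-valued $\rho^c\in C_c^\infty(Q_1)$ such that, for every $v$,
\begin{equation}\label{eq:parametrix}
v=\rho^c*v+K^c*(\partial_tv-cD^2v).
\end{equation}
Polynomials of degree at most $2$ are annihilated by convolution with $K^c$, and are fixed by convolution with $\rho^c$ or $\psi$. The Fourier transforms of $K^c$ and of its derivatives in $c$ are $O((1+|\omega|+|p|^2)^{-1})$. These kernels therefore map $H^{-2}_{\rm loc}$ to $L^2_{\rm loc}$.

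\begin{definition}
A \emph{local form} of type $(l,j)$ and radius $r$ is a multilinear map $G$ from $l$ inputs $\zeta\in C^1_{\rm loc}$ and $j$ inputs $v\in L^2_{\rm loc}$ to $H^{-2}_{\rm loc}$, symmetric in each group of inputs. Its restriction to an open set depends only on the inputs in the $r$-neighbourhood of that set. We require that
\[
\|G\|_z=\sup\big\{\|G[\dots]\|_{-,z}:\ \|\zeta\|_{C^1}\le1\text{ and }\textstyle\sup_y\|v\|_{L^2(Q_1(y))}\le1\text{ for all inputs}\big\}
\]
is finite. A random local form has \emph{level} $n$ if it is a translation covariant function of $(S_n\xi_{n'})_{n'\ge n}$, and its restriction to an open set depends only on these fields in the $r$-neighbourhood. We set $\nn{G}_q=\big\|\|G\|_0\big\|_{L^q}$ for $q\ge2$.
\end{definition}

The inputs $\zeta$ have as many components as the noise, while $v$ and the output take values in $\R^m$. The mean $\E G$ is translation invariant, so it obeys the Leibniz rule. It thus maps a tuple $\bm$ of monomials (times basis vectors) to a polynomial whose degree is at most the sum of their degrees. We define the \emph{weight} and the \emph{local coefficient} by
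\[
\nu(\bm)=2l+\text{the sum of the degrees in }\bm,\qquad\ell_\bm(G)=(\E G)[\bm](0).
\]

\begin{lemma}\label{lem:taylor}
Let $G$ be deterministic and translation invariant, let $s\in\{0,1,2,3\}$ and $\Lambda\ge1$. Let $f$ be the value of $G$ on inputs $\Lambda^{-2}\zeta(\Lambda^{-1}\cdot z)$ and $v(\Lambda^{-1}\cdot z)$, with the $\zeta$ bounded in $C^1$ and the $v$ bounded in $C^3$. Then
\[
\sup_y\|f\|_{-,y}\lesssim\Lambda^{-s}\|G\|_0+\max_{\nu(\bm)<s}|\ell_\bm(G)| .
\]
\end{lemma}

\begin{proof}
Expand the inputs at $y$, to degree $0$ for $\zeta$ and to degree $2$ for $v$. The remainders are $O(\Lambda^{-3})$ on $Q_{r+2}(y)$. A tuple of monomials of weight $\nu$ comes with a coefficient $O(\Lambda^{-\nu})$. It remains to treat the tuples with $\nu<s$. For those, the coefficients of the polynomial $G[\bm](z)=G[\bm(z+\cdot)](0)$ are linear combinations of the $\ell_{\bm'}(G)$ with $\nu(\bm')\le\nu(\bm)$.
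\end{proof}

The next lemma is the only place where independence is used. Set
\[
\Theta(\Lambda)=\Lambda^{(2-d_*/2)_+}\log(2\Lambda).
\]
Our choice of $\alpha$ gives $\Theta(\Lambda)=o(\Lambda^{2\alpha})$.

\begin{lemma}\label{lem:average}
For $y\in\Z^{1+d}\cap Q_{\Lambda+1}$, let $f_y$ be a distribution supported in $Q_1(y)$. Set $f^\Lambda(z)=\Lambda^2\sum_yf_y(\Lambda\cdot z)$. Then
\begin{equation}\label{eq:avg1}
\|f^\Lambda\|_{H^{-2}}\lesssim\Lambda^2\Big(\Lambda^{-d-2}\sum_y\|f_y\|_{H^{-2}}^2\Big)^{1/2}.
\end{equation}
Suppose also that each $f_y$ is centred and is a function of the restriction to $Q_r(y)$ of one family of fields, of range $3$ and of spatial period at least $\Lambda$. Then
\begin{equation}\label{eq:avg2}
\big\|\|f^\Lambda\|_{H^{-2}}\big\|_{L^q}\lesssim\Theta(\Lambda)\max_y\big\|\|f_y\|_{H^{-2}}\big\|_{L^q}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\|\cdot\|_{(\Lambda)}$ be the Hilbert norm with Fourier weight $(\Lambda^{-2}+|\omega|+|p|^2)^{-1}$. By scaling,
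\[
\|f^\Lambda\|_{H^{-2}}=\Lambda^{-(d+2)/2}\Big\|\sum_yf_y\Big\|_{(\Lambda)} .
\]
The supports have bounded overlap, so duality gives $\|\sum f_y\|^2_{H^{-2}}\lesssim\sum\|f_y\|^2_{H^{-2}}$ for any subfamily. Together with $\|\cdot\|_{(\Lambda)}\le\Lambda^2\|\cdot\|_{H^{-2}}$, this proves \eqref{eq:avg1}.

For \eqref{eq:avg2}, we group the $f_y$ into blocks $F$. If $d_*=d+2$, a block is a single $f_y$. If $d_*=d$, it is the sum of the $f_y$ with a given spatial coordinate. We claim that $\|F\|_{(\Lambda)}\lesssim\Theta(\Lambda)\|F\|_{H^{-2}}$. Only the frequencies with $|\omega|+|p|^2\le1$ matter. By the support condition,
\[
\sup_{|\omega|,|p|\le1}|\hat F|^2\lesssim\|F\|_{H^{-2}}^2\quad\text{if }d_*=d+2,\qquad
\int_{-1}^1\sup_{|p|\le1}|\hat F|^2\,d\omega\lesssim\|F\|_{H^{-2}}^2\quad\text{if }d_*=d .
\]
The integral of the squared weight over these frequencies, taken in $(\omega,p)$ in the first case and in $p$ in the second, is $O(\Theta(\Lambda)^2)$. This proves the claim.

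The blocks split into a bounded number of families of mutually independent centred variables. For each family, the Marcinkiewicz--Zygmund inequality in Hilbert spaces gives
\[
\Big\|\big\|\textstyle\sum F\big\|_{(\Lambda)}\Big\|_{L^q}^2\lesssim\sum_F\big\|\|F\|_{(\Lambda)}\big\|^2_{L^q}\lesssim\Theta(\Lambda)^2\sum_y\big\|\|f_y\|_{H^{-2}}\big\|_{L^q}^2 .
\]
There are $O(\Lambda^{d+2})$ points $y$, and \eqref{eq:avg2} follows.
\end{proof}

We now define two linear maps from level $n+1$ to level $n$. The substitutions are made in every input:
\[
(\cD G)[\zeta,v](z)=4\,G\big[\tfrac14\zeta(\tfrac12\cdot),v(\tfrac12\cdot)\big](2\cdot z),\qquad(\cA G)[\zeta,v]=(\cD G)[\zeta,\rho^{A(a)}*v].
\]
Both are bounded for $\nn{\cdot}_q$. The map $\cA$ turns the radius $r$ into $r/2+1$, and
\begin{equation}\label{eq:scaleloc}
\ell_\bm(\cA G)=\ell_\bm(\cD G)=2^{2-\nu(\bm)}\ell_\bm(G)\qquad\text{if }\nu(\bm)\le2 .
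\end{equation}

A tuple $\bm$ is \emph{relevant at order $k\in\N$} if $k\alpha+\nu(\bm)\le2$. For $k\geq 1$ the inequality is then strict, because $\alpha$ is irrational. Let $[G]_k$ be the maximum of $|\ell_\bm(G)|$ over the relevant tuples. If $k=1$ and $l=0$, we add to it the maximum of $\big\|\|G[e_1,\dots,e_j]\|_{-,0}\big\|_{L^q}$ over constant inputs $e_i$ taken from the standard basis.

\begin{proposition}\label{prop:contract}
Given $k,l,j,r,q$, there are $L\in\N$ and $C$ such that
\[
\nn{\cA^LG}_q\le\tfrac12\,2^{Lk\alpha}\nn{G}_q+C[G]_k
\]
for every random local form $G$ of type $(l,j)$, radius $r$ and level at least $L$, provided that $G$ is deterministic if $k=0$.
\end{proposition}

\begin{proof}
Let $\Lambda=2^L$ and $\rho=\rho^{A(a)}$. Implicit constants in this proof do not depend on $L$. We have $\cA^LG[\zeta,v]=\cD^LG[\zeta,\rho^{(L)}*v]$. The kernel $\rho^{(L)}$ is supported in $Q_2$, and its Fourier transform is the product of the matrices $\hat\rho(2^{-i}\cdot(\omega,p))$ for $0\le i<L$. Since $\hat\rho$ is a Schwartz function with $\hat\rho(0)=\mathrm{Id}$,
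\[
\sup_{\omega,p}\prod_{i\ge1}\max\big(1,|\hat\rho(2^{-i}\cdot(\omega,p))|\big)<\infty .
\]
Hence all derivatives of $\tilde v=\rho^{(L)}*v$ are bounded, uniformly in $L$ and in normalised inputs $v$.

We first treat the mean. Let $s\in\{0,1,2,3\}$ be minimal with $k\alpha+s>2$. By Lemma~\ref{lem:taylor} and \eqref{eq:avg1},
\[
\|\cA^L\E G\|_0\lesssim\Lambda^{2-s}\nn{G}_q+\Lambda^2[G]_k ,
\]
and $\Lambda^{2-s}=o(\Lambda^{k\alpha})$. This settles the case $k=0$.

Let $k\ge1$ and $G^\circ=G-\E G$. If $l\ge1$, an input $\zeta$ provides a factor $\Lambda^{-2}$. Then \eqref{eq:avg1} gives $\nn{\cA^LG^\circ}_q\lesssim\nn{G}_q$, which suffices.

Let $l=0$. Only the values of the $\tilde v$ on $Q_{r+1}$ matter. After a smooth cut-off, we expand each $\tilde v$ in a Fourier series on a fixed larger box. The coefficients decay faster than any power, uniformly in $v$ and $L$. It is therefore enough to estimate $\cD^LG^\circ$ on deterministic inputs, with a bound proportional to their $C^1$ norms. Let $\mathbf v$ be such a tuple of inputs, composed with $z\mapsto\Lambda^{-1}\cdot z$, and set $f_y=\pi_yG^\circ[\mathbf v]$. Then \eqref{eq:avg2} gives
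\[
\nn{\cA^LG^\circ}_q\lesssim\Theta(\Lambda)\nn{G}_q ,
\]
which suffices for $k\ge2$.

For $k=1$, write $f_y=\pi_yG^\circ[\mathbf v(y)]+f_y'$. The first term has constant inputs, and we use \eqref{eq:avg1} for it. The second term is centred and of size $O(\Lambda^{-1}\nn{G}_q)$, and we use \eqref{eq:avg2}. Thus
\[
\nn{\cA^LG^\circ}_q\lesssim\Lambda^{-1}\Theta(\Lambda)\nn{G}_q+\Lambda^2[G]_1 .
\]
Since $\alpha<1$, we have $\Lambda^{-1}\Theta(\Lambda)=o(\Lambda^\alpha)$. In every case the claim follows by taking $L$ large.
\end{proof}

\section{Flat series and effective equations}\label{sec:flat}

For $\mu=(k,l,j)\in\N^3$ we set $|\mu|=k+l+j$, and we call $k$ the \emph{order} of $\mu$. We write $\prec$ for the lexicographic order on $(|\mu|,k,l)$. Each $\mu$ has finitely many predecessors.

\begin{definition}
A \emph{series} of level $n$ is a family of random local forms $G^a_\mu$ of level $n$ and type $(l,j)$, indexed by $\mu\ne0$ and smooth in $a\in\R^m$. We write it as the formal sum $G^a[\zeta,v]=\sum_\mu G^a_\mu[\zeta^{\otimes l},v^{\otimes j}]$. Orders add when series are multiplied or composed. The series is \emph{flat} if, for all $e\in\R^m$,
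\begin{equation}\label{eq:flat}
\partial_aG^a_{(k,l,j)}[\,\cdots]\,e=(j+1)\,G^a_{(k,l,j+1)}[\,\cdots,e].
\end{equation}
It is \emph{normalised} if its components with $|\mu|=1$ are
\begin{equation}\label{eq:normal}
G^a_{(0,0,1)}[v]=A(a)D^2v,\qquad G^a_{(0,1,0)}[\zeta]=\sigma(a)\zeta,\qquad G^a_{(1,0,0)}=\sigma(a)S_n\xi_n+4^{-n}g^0(a).
\end{equation}
\end{definition}

Flatness says that the series depends on $(a,v)$ only through $a+v$. The input $\zeta$ stands for the part of the noise above the current scale. The order counts the factors of noise below that scale, and $g$ counts as one such factor.

Let $G$ be a flat normalised series of level $n+1$. We define a series $\cT_nG$ of level $n$ in three steps. First, we rescale and insert one more layer of noise:
\begin{equation}\label{eq:defF}
F^a[\zeta,v]=(\cD G^a)[\zeta+\theta_n,v],\qquad\theta_n=S_n(\xi_n-\xi_{n+1})=S_n(\zeta_{n+1}-\zeta_n),
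\end{equation}
where $\theta_n$ has order one. Next, we set $c(z)=A(a+\psi*v(z))$ and let $w=w^a[\zeta,v]$ be the series solving
\begin{equation}\label{eq:defw}
w(z)=\Big(\rho^{c}*v+K^{c}*\big(F^a[\zeta,w]-cD^2w\big)\Big)(z)\Big|_{c=c(z)} .
\end{equation}
Finally, we set
\begin{equation}\label{eq:defT}
(\cT_nG)^a[\zeta,v]=F^a[\zeta,w]+c(\cdot)\,D^2(v-w).
\end{equation}
In \eqref{eq:defw} and \eqref{eq:defT}, every function of $c(z)$ stands for its Taylor series in $\psi*v(z)$.

The motivation is the following. If $\partial_tv=F^a[\zeta,v]$, then \eqref{eq:parametrix} shows that $w=v$ solves \eqref{eq:defw}. So $\cT_nG$ and $F$ agree on solutions. For general $v$, however, the nonlinear terms of $F$ are now evaluated on a mollified input.

\begin{lemma}\label{lem:step}
Equation \eqref{eq:defw} has a unique solution, and $\cT_nG$ is flat and normalised. For $|\mu|\ge2$,
\begin{equation}\label{eq:triangular}
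(\cT_nG)_\mu=\cA G_\mu+E_\mu .
\end{equation}
Here $E_\mu$ is a finite sum of compositions of $\theta_n$, of the $\cD G_{\mu'}$ with $\mu'\prec\mu$, and of bounded local operations. These operations and the shape of the sum do not depend on $n$ or $G$. In each term, the orders add up to the order of $\mu$.
\end{lemma}

\begin{proof}
The series $F$ is flat and normalised. Let $F^{\ge2}$ be its part with $|\mu|\geq2$. Then
\[
F[\zeta,w]-cD^2w=\sigma(a)\zeta+F_{(1,0,0)}+(A(a)-c)D^2w+F^{\ge2}[\zeta,w].
\]
Since $c(z)-A(a)$ has no constant term, \eqref{eq:defw} determines $w_\mu$ by induction on $|\mu|$. The part of $w$ with $|\mu|=1$ is
\begin{equation}\label{eq:w1}
\rho^{A(a)}*v+K^{A(a)}*\big(\sigma(a)\zeta\big)+K^{A(a)}*F_{(1,0,0)} .
\end{equation}
The operations used are convolutions with smooth kernels, multiplications by smooth functions, $D^2:L^2_{\rm loc}\to H^{-2}_{\rm loc}$, and convolutions with $c$-derivatives of $K^c$, which map $H^{-2}_{\rm loc}$ to $L^2_{\rm loc}$. All of them are bounded and local.

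By \eqref{eq:defT}, the series $\cT_nG$ and $F$ have the same components with $|\mu|=1$. The other components of $\cT_nG$ add up to
\[
F^{\ge2}[\zeta,w]+(c-A(a))D^2(v-w).
\]
In the $\mu$-component of this expression, a form $G_{\mu'}$ with $|\mu'|\ge|\mu|$ can only occur when $|\mu'|=|\mu|$. It is then evaluated on $\zeta+\theta_n$ and on \eqref{eq:w1}. Choosing $\zeta$ and $\rho^{A(a)}*v$ in all inputs gives $\cA G_\mu$. Any other choice either increases $k$, or keeps $k$ and increases $l$. So $\mu'\prec\mu$ in those terms, which proves \eqref{eq:triangular}.

For flatness, let $X$ be the derivation $\partial_a[\,\cdot\,]e-D_v[\,\cdot\,]e$. It annihilates $a+v$, $c(z)$ and $F$. Add $a$ to both sides of \eqref{eq:defw} and use $\rho^c*a=a$. Then $Y=X(a+w)$ solves
\[
Y=K^c*\big(D_vF[\zeta,w]Y-cD^2Y\big)\big|_{c=c(z)} .
\]
The right-hand side raises $|\mu|$ by at least one, so $Y=0$. Hence $X$ annihilates \eqref{eq:defT}.
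\end{proof}

In the absence of noise, the local coefficients of weight at most two are only rescaled.

\begin{lemma}\label{lem:conserve}
If $G$ is deterministic and $\theta_n=0$, then $\ell_\bm((\cT_nG)_\mu)=2^{2-\nu(\bm)}\ell_\bm(G_\mu)$ for all $\mu$ and all $\bm$ with $\nu(\bm)\le2$.
\end{lemma}

\begin{proof}
Evaluate the components of \eqref{eq:defw} on tuples of monomials of weight at most $2$. By induction on $|\mu|$, every function to which a kernel is applied is a polynomial of degree at most $2$. For every $c$, such polynomials are annihilated by $K^c$ and fixed by $\rho^c$. Therefore $w-v$ vanishes on these tuples. By \eqref{eq:defT}, $\cT_nG$ agrees with $F=\cD G$ on them, and \eqref{eq:scaleloc} concludes.
\end{proof}

\section{Counterterms and stochastic estimates}\label{sec:ren}

Let $b$ be a collection of smooth functions $b^0_k$, for $1\le k<2/\alpha$, and $b^i_k$, for $1\le k<1/\alpha$ and $1\le i\le d$. We require $b_1=g$, and we set all other $b_k$ to zero. Consider the equation
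\begin{equation}\label{eq:bare}
\partial_tu=A(u)D^2u+B^{ij}(u)(\partial_iu,\partial_ju)+\sigma(u)\xi+\sum_{k\ge1}\big(b_k^0(u)+b_k^i(u)\partial_iu\big).
\end{equation}
Its \emph{bare series} $\mathring G_n$ is the Taylor series in $v$ of
\[
A(\bar v)D^2v+B^{ij}(\bar v)(\partial_i\bar v,\partial_j\bar v)+\sigma(\bar v)\zeta+\sum_{k\ge1}\big(4^{-n}b^0_k(\bar v)+2^{-n}b_k^i(\bar v)\partial_i\bar v\big),\qquad\bar v=a+\psi*v,
\]
where $b_k$ has order $k$. It is flat, and it is normalised for $n\ge n_0$. The restrictions on $k$ give $\|\mathring G_{n,\mu}\|_0\le C_b2^{-nk\alpha}$.

We will repeatedly use the following consequence of Section~\ref{sec:forms}. Suppose that $G_n=\cT_nG_{n+1}$, starting from a bare series at some level, and let $E_{n,\mu}$ be the corresponding term in \eqref{eq:triangular}. By induction along $\prec$, the radius $r_n$ of $G_{n,\mu}$ satisfies $r_n\le\max(r_{n+1}/2+1,C_\mu)$. It is thus bounded in terms of $\mu$ only. For $|\mu|\ge2$, set $x_n=2^{nk\alpha}\nn{G_{n,\mu}}_q$. Iterating \eqref{eq:triangular} and applying Proposition~\ref{prop:contract} gives
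\begin{equation}\label{eq:recursion}
x_n\le\tfrac12x_{n+L}+C\,2^{nk\alpha}\Big([G_{n+L,\mu}]_k+\sum_{i=0}^{L-1}\nn{E_{n+i,\mu}}_q\Big).
\end{equation}
By linearity of $\cA$, the same inequality holds for the difference of two such sequences.

\begin{proposition}\label{prop:limit}
For $n\ge n_0$, the limit $G_n=\lim_{M\to\infty}\cT_n\cdots\cT_{M-1}\mathring G_M$ exists componentwise, locally uniformly in $a$. It is deterministic, flat and normalised, and $G_n=\cT_nG_{n+1}$. Moreover $\|G_{n,\mu}\|_0\le C_b2^{-nk\alpha}$, and $G_n$ has the same local coefficients of weight at most $2$ as $\mathring G_n$.
\end{proposition}

\begin{proof}
Constants may depend on $b$ here. Let $G_n^M$ be the series before the limit. By Lemma~\ref{lem:conserve}, it has the same local coefficients of weight at most $2$ as $\mathring G_n$. Hence $[G^M_{n,\mu}]_k\lesssim2^{-nk\alpha}$. We argue by induction along $\prec$, the case $|\mu|=1$ being \eqref{eq:normal}. By the induction hypothesis, $E_{n,\mu}$ is $O(2^{-nk\alpha})$. So $x_n$ is bounded for $M-L<n\le M$, and then for all $n_0\le n\le M$ by \eqref{eq:recursion}, uniformly in $M$.

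Now set
\[
\bar x_n=2^{nk\alpha}\limsup_{M,M'\to\infty}\sup_a\|G^{M}_{n,\mu}-G_{n,\mu}^{M'}\|_0 .
\]
The difference has no relevant coefficients, and the $E_{n,\mu}$ converge by the induction hypothesis. Thus \eqref{eq:recursion} gives $\bar x_n\le\frac12\bar x_{n+L}$. As $\bar x_n$ is bounded, it vanishes. All stated properties pass to the limit, flatness in its integrated form.
\end{proof}

For $n<n_0$ we set $G_n=\cT_nG_{n+1}$. We call $(G_n)_{n\ge0}$ the \emph{effective series} of \eqref{eq:bare}. The counterterms are fixed by a condition at the unit scale.

\begin{proposition}\label{prop:choice}
There is a unique choice of $(b_k)_{k\ge2}$ such that
\begin{equation}\label{eq:condition}
\ell_\bm(G^a_{0,\mu})=0\qquad\text{for all $a$, all $\mu$ of order $k\ge2$ and all $\bm$ relevant at order $k$.}
\end{equation}
For orders $k\le1$ and all $n\ge0$, the series $G_n$ and $\mathring G_n$ have the same relevant coefficients.
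\end{proposition}

\begin{proof}
The components of order $0$ do not depend on the noise. Those of order $1$ are affine in the centred fields $\xi_n$. Their means are therefore the same as for zero noise, and the last claim follows from Lemma~\ref{lem:conserve}.

Let $k\ge2$. A relevant tuple has weight $0$ or $1$. It has $l=0$ and consists of constants and at most one spatial coordinate. By flatness, all relevant coefficients of order $k$ are multiples of $a$-derivatives of
\begin{equation}\label{eq:two}
\E G^a_{0,(k,0,0)}\quad(\text{if }k\alpha<2),\qquad\big(\E G^a_{0,(k,0,1)}\big)[x_ie](0)\quad(\text{if }k\alpha<1).
\end{equation}
The components of order $k$ do not depend on $b_{k'}$ for $k'>k$. If $b_k$ is changed by $\delta b$, their change obeys a linear recursion involving only components of order $0$. This change is thus the same as for zero noise. By Lemma~\ref{lem:conserve}, the functions in \eqref{eq:two} change by $\delta b^0(a)$ and $\delta b^i(a)e$. Hence \eqref{eq:condition} determines $b_2,b_3,\dots$ in turn.
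\end{proof}

From now on $b$ is chosen in this way. For the regular noise $\xi^\eps$, the counterterms of Theorem~\ref{thm:main} are $b_\eps=\sum_{k\ge2}b_k$.

\begin{theorem}\label{thm:stoch}
For all $\mu=(k,l,j)$ and $q<\infty$, one has $\nn{G^a_{n,\mu}}_q\lesssim2^{-nk\alpha}$, uniformly in $n$ and $n_0$.
\end{theorem}

\begin{proof}
We use induction along $\prec$, for all $q$ at once. For $|\mu|=1$, the claim follows from \eqref{eq:normal} and \eqref{eq:regnoise}. Let $|\mu|\ge2$. By Lemma~\ref{lem:step}, the induction hypothesis and H\"older's inequality,
\begin{equation}\label{eq:Ebound}
\nn{E_{n,\mu}}_q\lesssim2^{-nk\alpha}.
\end{equation}

We claim that $[G_{n,\mu}]_k\lesssim2^{-nk\alpha}$. For $k\le1$, the relevant coefficients are those of $\mathring G_n$, which involve only $A,B,\sigma,g$. The extra term in $[\,\cdot\,]_1$ is controlled by \eqref{eq:regnoise}, because flatness expresses it through $a$-derivatives of $\sigma(a)S_n\xi_n+4^{-n}g^0(a)$.

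For $k\ge2$ and $\bm$ relevant, set $y_n=2^{nk\alpha}|\ell_\bm(G_{n,\mu})|$. All norms are equivalent on polynomials of bounded degree, so $|\ell_\bm(E_{n,\mu})|\lesssim\nn{E_{n,\mu}}_q$. From \eqref{eq:triangular}, \eqref{eq:scaleloc} and \eqref{eq:Ebound} we get
\[
y_{n+1}\le2^{k\alpha+\nu(\bm)-2}(y_n+C).
\]
The exponent is negative, and $y_0=0$ by \eqref{eq:condition}. So $y_n$ is bounded, which proves the claim.

Now \eqref{eq:recursion} reads $x_n\le\frac12x_{n+L}+C$, with $C$ independent of $n_0$. By Proposition~\ref{prop:limit}, $\sup_nx_n$ is finite. It is therefore at most $2C$.
\end{proof}

\begin{corollary}\label{cor:R}
Fix $N\in\N$, a ball of values of $a$ and a bounded time interval. There is a random variable $R\ge1$, with all moments bounded independently of $n_0$, such that
\[
\|G^a_{n,\mu}\|_z\lesssim(R\,2^{-n\beta})^k,\qquad\|S_n\zeta_n\|_{C^1(Q_1(z))}\le R\,2^{-n\beta}.
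\]
This holds for all $n$, all $|\mu|\le N+1$, all $a$ in the ball, and all $z$ such that the time of $2^{-n}\cdot z$ lies in the interval.
\end{corollary}

\begin{proof}
For $k=0$ the forms are deterministic. Let $k\ge1$. By flatness, Theorem~\ref{thm:stoch} also bounds the $a$-derivatives of $G^a_{n,\mu}$. Sobolev embedding then puts the supremum over $a$ inside the $L^q$ norm. By periodicity, only $O(2^{n(d+2)})$ unit boxes matter at level $n$. As $\beta<\alpha$, a union bound with $q$ large gives the claim. The same union bound applies to $S_n\zeta_n$.
\end{proof}

\begin{remark}\label{rem:equiv}
The construction commutes with invertible linear changes of the unknown and of the noise. Indeed, the cut-offs are scalar, so conjugating $c$ by a matrix conjugates $K^c$ and $\rho^c$. Likewise, block diagonal $c$ give block diagonal kernels. For two uncoupled systems driven by a jointly regular pair of noises, the effective series and the counterterms are therefore those of the two separate systems.
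\end{remark}

\begin{remark}
By induction on $k$, the value $b_k(a)$ depends only on finitely many derivatives of $A,B,g,\sigma$ at $a$. Theorem~\ref{thm:stoch} at level $n_0$ gives $b_k^0=O(\eps^{k\alpha-2})$ and $b^i_k=O(\eps^{k\alpha-1})$ for the noise $\xi^\eps$. For the scalar equation with additive noise, the Taylor coefficients of $A$ at $a$ play the role of the variables $z_k$ of \cite{LOT,BK}. In these variables, the derivative $\partial_a$ in \eqref{eq:flat} is $D^{(0)}=\sum_k(k+1)z_{k+1}\partial_{z_k}$.
\end{remark}

\section{An a priori bound for smooth solutions}\label{sec:apriori}

This section is deterministic. Fix an integer $N\ge2+2/\eta$ and a number $H_0\ge1$. Let $R$ be given by Corollary~\ref{cor:R}, for the ball $\{|a|\le H_0+1\}$ and a time interval containing all times considered. Let $u$ be a smooth solution of \eqref{eq:bare} on $[0,T]\times\T^d$, with $T\le1$, and suppose that
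\[
\sup|u|\le H_0+1,\qquad[u]_\eta:=\sup_{z\ne z'}\frac{|u(z)-u(z')|}{|z-z'|^\eta}\le H .
\]
Constants may depend on $H_0$, but not on $H$, $R$, $T$ or $u$. We set
\[
u_n(z)=u(2^{-n}\cdot z),\qquad\delta_n=H2^{-n\eta}+R\,2^{-n\beta}.
\]

\begin{proposition}\label{prop:interior}
There are $r_0$ and $\delta_*\in(0,1)$ with the following property. If $\delta_n\le\delta_*$ and the time of $z$ lies in $[r_0,4^nT-r_0]$, then, with $a=u_n(z)$,
\begin{equation}\label{eq:interior}
\big\|\partial_tu_n-A(a)D^2u_n-\sigma(a)S_n\xi-4^{-n}g^0(a)\big\|_{-,z}\lesssim\delta_n^2 .
\end{equation}
\end{proposition}

\begin{proof}
The superscript $\le N$ denotes truncation to $|\mu|\le N$. Define
\[
J_n^a=G_n^{a,\le N}[S_n\zeta_n,u_n-a],\qquad J_n=\sum_y\pi_yJ_n^{u_n(y)},\qquad e_n=\sup_z\|\partial_tu_n-J_n\|_{-,z}.
\]
The supremum is over the $z$ with time in $[r_0,4^nT-r_0]$. We will prove that
\begin{equation}\label{eq:en}
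e_n\lesssim\delta_n^{N+1}.
\end{equation}
If $|a-u_n(z)|\lesssim\delta_n$, then by Corollary~\ref{cor:R} the $\mu$-component of $J_n^a$ is $O(\delta_n^{|\mu|})$ on any fixed neighbourhood of $z$. So \eqref{eq:interior} follows from \eqref{eq:en}, \eqref{eq:normal} and the first step below.

\medskip\noindent
\emph{Step 1: changing the base point.} By flatness, the derivative of $J^a_n$ in $a$ is a telescoping sum. What remains is
\[
\partial_aJ_n^a\,e=\sum_{|\mu|=N}(j+1)\,G^a_{n,(k,l,j+1)}\big[(S_n\zeta_n)^{\otimes l},(u_n-a)^{\otimes j},e\big]=O(\delta_n^N|e|).
\]
Integrating along segments in the ball, we obtain
\begin{equation}\label{eq:base}
\|J_n-J_n^a\|_{-,z}\lesssim\delta_n^{N+1}\qquad\text{whenever }|a-u_n(z)|\lesssim\delta_n,\ |a|\le H_0+1 .
\end{equation}

\medskip\noindent
\emph{Step 2: changing the scale.} Let $I_n(z)=4J_{n+1}(2\cdot z)-J_n(z)$. We claim that
\begin{equation}\label{eq:increment}
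\|I_n\|_{-,z}\lesssim\delta_n^{N+1}+\delta_ne_{n+1}
\end{equation}
if the time of $z$ lies in $[r_0-4,4^nT-r_0+4]$. The argument takes place in a ball around $z$ whose radius depends only on $N$. If $r_0$ is large, the dilation of this ball by $2$ lies in the region defining $e_{n+1}$, since dilation multiplies times by $4$. This fixes $r_0$.

Let $a=u_n(z)$, $v=u_n-a$ and $\zeta=S_n\zeta_n$. Let $F$ and $w$ be the series \eqref{eq:defF} and \eqref{eq:defw} built from $G_{n+1}$. The substitution in \eqref{eq:defF} preserves $|\mu|$, and $\zeta+\theta_n=S_n\zeta_{n+1}$. Hence $F^{\le N}[\zeta,v]=4J^a_{n+1}(2\,\cdot)$. By \eqref{eq:base} at level $n+1$,
\begin{equation}\label{eq:onshell}
\partial_tv=F^{\le N}[\zeta,v]+O(e_{n+1}+\delta_n^{N+1})\qquad\text{in }H^{-2}_{\rm loc}.
\end{equation}

Let $\Psi$ be the right-hand side of \eqref{eq:defw}, viewed as a map of the unknown, with two truncations. We replace $F$ by $F^{\le N}$. We replace the kernels $\rho^c$, $K^c$ and $K^cc^{ij}$ by their Taylor polynomials of degree $N$ in $\psi*v(z)$. The identity \eqref{eq:parametrix} holds for every $c$, so it also holds for these Taylor polynomials. With \eqref{eq:onshell}, it gives
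\[
v=\Psi(v)+O(e_{n+1}+\delta_n^{N+1})\qquad\text{in }L^2_{\rm loc}.
\]
The function $\bar w=w^{\le N}[\zeta,v]$ satisfies $\bar w=\Psi(\bar w)+O(\delta_n^{N+1})$, because the terms with $|\mu|\le N$ cancel by \eqref{eq:defw}. Both $v$ and $\bar w$ are $O(\delta_n)$.

In $\Psi$, the linear part $A(a)D^2$ of $F$ cancels against $cD^2$ up to $O(\delta_n)$. On functions of size $O(\delta_n)$, the map $\Psi$ is therefore Lipschitz with constant $O(\delta_n)$, from $L^2$ of a ball to $L^2$ of a ball whose radius is smaller by a fixed amount. Applying this $N$ times yields
\[
v-\bar w=O(e_{n+1}+\delta_n^{N+1})\qquad\text{in }L^2_{\rm loc}.
\]
By \eqref{eq:defT},
\[
J_n^a-F^{\le N}[\zeta,v]=F^{\le N}[\zeta,\bar w]-F^{\le N}[\zeta,v]+c^{\le N}D^2(v-\bar w)+O(\delta_n^{N+1}).
\]
The terms $A(a)D^2(v-\bar w)$ cancel once more. So the right-hand side is $O(\delta_ne_{n+1}+\delta_n^{N+1})$. Together with \eqref{eq:base}, this proves \eqref{eq:increment}.

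\medskip\noindent
\emph{Step 3: very small scales.} We claim that $e_M=O(8^{-M})$ as $M\to\infty$, with a constant that may depend on $u$, $\xi$ and $b$. Let $M\ge n_0$, so that $\zeta_M=\xi$. By Proposition~\ref{prop:limit}, the components of $G_M-\mathring G_M$ are bounded and have no local coefficients of weight at most $2$. By Lemma~\ref{lem:taylor} with $s=3$ and $\Lambda=2^M$, replacing $G_M$ by $\mathring G_M$ changes $J_M$ by $O(8^{-M})$.

For the bare series, note that $\psi*u_M=u_M+O(8^{-M})$ in $C^1$, and that $u_M-u_M(y)=O(2^{-M})$ near $y$. The terms removed by the truncation are $O(8^{-M})$, since $N>2+2/\alpha$. What remains is the right-hand side of the rescaled equation \eqref{eq:bare}, which equals $\partial_tu_M$. This proves the claim.

\medskip\noindent
\emph{Step 4: summing over the scales.} For $M>n$ we have the identity
\[
\partial_tu_n-J_n=\sum_{n'=n}^{M-1}4^{n'-n}I_{n'}(2^{n'-n}\cdot)+4^{M-n}(\partial_tu_M-J_M)(2^{M-n}\cdot).
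\]
We estimate each term by \eqref{eq:avg1}, whose constant does not depend on $\Lambda=2^{n'-n}$. The lattice points involved lie at a time distance at least $\Lambda^2r_0-(\Lambda+1)^2\ge r_0-4$ from the ends of the time interval, so \eqref{eq:increment} applies. The last term tends to zero by Step 3. Hence
\[
4^ne_n\lesssim\sum_{n'\ge n}4^{n'}\big(\delta_{n'}^{N+1}+\delta_{n'}e_{n'+1}\big).
\]
We have $\delta_{n'}\le2^{-(n'-n)\eta}\delta_n$ and $(N+1)\eta>2$. The quantity $\bar e=\sup_{n'\ge n}4^{n'}e_{n'}$ is finite by Step 3, and it satisfies $\bar e\lesssim4^n\delta_n^{N+1}+\delta_n\bar e$. For $\delta_*$ small, the last term is absorbed and \eqref{eq:en} follows.
\end{proof}

The interior estimate improves on the assumed H\"older exponent, and it is integrable up to the initial time.

\begin{lemma}\label{lem:schauder}
There are constants $C_0\ge1$ and $C$ such that, if $HT^{\eta/2}+RT^{\beta/2}\le\delta_*$, then
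\[
[u]_\eta\le C_0\|u(0)\|_\eta+C(H^2+R)\,T^{(\beta-\eta)/2}.
\]
\end{lemma}

\begin{proof}
Let $\Gamma=H^2+R$. Fix a point $z$, and set $a=u(z)$ and $f=\mathbf 1_{0<t<T}(\partial_t-A(a)D^2)u$. By a test function of scale $\lambda$ at $y$, we mean $\varphi^\lambda_y$ with $\varphi$ supported in $Q_1$ and bounded in $C^2$. Let $\lambda\le\sqrt T$ be dyadic.

Suppose first that the time of $y$ lies in $[r_0\lambda^2,T-r_0\lambda^2]$. We use \eqref{eq:interior} at $y$, and then replace $A(u(y))$ by $A(a)$. Since $\beta\le2\eta$ and $|D^2u(\varphi_y^\lambda)|\lesssim H\lambda^{\eta-2}$, we get
\[
|f(\varphi_y^\lambda)|\lesssim\Gamma\lambda^{\beta-2}+H^2|y-z|^\eta\lambda^{\eta-2}.
\]
For general $y$, we split $\varphi^\lambda_y$ by a Whitney partition of unity of the strip $0<t<T$. For each dyadic $\lambda'\le\lambda$, this gives $O((\lambda/\lambda')^d)$ pieces. Each piece is $O((\lambda'/\lambda)^{d+2})$ times a test function of scale $\lambda'$ to which the previous bound applies. The decomposition is legitimate because $f$ is a bounded function. Summing over $\lambda'$, we obtain for all $y$
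\begin{equation}\label{eq:fbound}
|f(\varphi^\lambda_y)|\lesssim\lambda^{-2}\sum_{\lambda'\le\lambda}\Big(\Gamma(\lambda')^\beta+H^2(\lambda+|y-z|)^\eta(\lambda')^\eta\Big)\lesssim\Gamma\lambda^{\beta-2}\Big(1+\frac{|y-z|}\lambda\Big)^\eta .
\end{equation}

By Duhamel's formula, $u$ is the sum of $P^{A(a)}*f$ and of the solution of the homogeneous equation with datum $u(0)$. The seminorm of the latter is $O(\|u(0)\|_\eta)$. On times at most $T$, decompose $P^{A(a)}$ into dyadic pieces and a tail. The piece of scale $\lambda\le\sqrt T$ is $\lambda^2$ times a test function. The tail is a sum of translates of such pieces at the largest scale, with Gaussian weights.

Let $|z'-z|=\ell\le\sqrt T$, and consider the increment of $P^{A(a)}*f$ between $z$ and $z'$. By \eqref{eq:fbound}, a scale $\lambda\le\ell$ contributes $O(\Gamma\lambda^{\beta-\eta}\ell^\eta)$. A scale $\lambda>\ell$ contributes $O(\Gamma\lambda^{\beta-1}\ell)$, since the increment of the kernel gains a factor $\ell/\lambda$. The tail behaves like the largest scale. As $\eta<\beta<1$, the total is $O(\Gamma\ell^\beta)$. This proves the claim for $|z-z'|\le\sqrt T$. For more distant points, we compare each of them with the point below it at time $0$.
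\end{proof}

\begin{theorem}\label{thm:apriori}
There are $H_1\geq1$ and $c_1>0$, depending on $H_0$ but not on $n_0$, with the following property. If $u(t_0)$ is smooth, $\|u(t_0)\|_\eta\le H_0$ and $T\le c_1R^{-2/(\beta-\eta)}$, then the classical solution of \eqref{eq:bare} exists on $[t_0,t_0+T]$, and its parabolic $C^\eta$ norm there is at most $H_1$.
\end{theorem}

\begin{proof}
Take $t_0=0$. We use two classical facts about Petrovsky parabolic systems \cite{Eid}, \cite[Ch.~VII]{LSU}. Quasi-linear systems with smooth data have unique maximal smooth solutions. Linear systems with $C^\eta$ coefficients obey the Schauder estimate, which bounds the $C^{2+\eta}$ norm of the solution by that of the initial datum and the $C^\eta$ norm of the right-hand side.

If $u$ is bounded in the parabolic space $C^\eta$, this estimate and interpolation give
\[
\|u\|_{C^{2+\eta}}\lesssim1+(1+\|\nabla u\|_\infty)\|\nabla u\|_{C^\eta}\lesssim1+\|u\|_{C^{2+\eta}}^{1-\eta/2},
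\]
with constants depending on all the data. So the smooth solution continues as long as its $C^\eta$ norm stays bounded.

Set $H=2C_0H_0$ and take $c_1$ small. As long as $\sup|u|\le H_0+1$ and $[u]_\eta\le H$, Lemma~\ref{lem:schauder} applies and gives $[u]_\eta\le\frac34H$. Also $\sup|u|\le H_0+HT^{\eta/2}\le H_0+\frac12$. Since $u$ is smooth, both quantities are continuous in the final time. The bounds therefore persist up to time $T$.
\end{proof}

\section{Convergence of the renormalised solutions}\label{sec:conv}

The class of systems \eqref{eq:main} is stable under difference quotients. For this reason, the a priori bound already contains a stability estimate. Even for a scalar equation, this step requires the bound for systems.

\begin{proposition}\label{prop:stable}
Fix two mollifiers, numbers $T,H\ge1$ and $p<1$. There is $C$ such that, whenever $(\eps\vee\bar\eps)^\kappa\le h\le1/C$, the following holds with probability at least $p$. Let $u$ and $\bar u$ be maximal smooth solutions of \eqref{eq:ren} for $\xi^\eps$ and $\bar\xi^{\bar\eps}$, with $\|u(0)-\bar u(0)\|_\eta\le h$. If one of them exists on $[0,T']$, where $T'\le T$, and is bounded there by $H$ in $C^\eta(\T^d)$, then both exist on $[0,T']$ and
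\[
\sup_{t\le T'}\|u(t)-\bar u(t)\|_\eta\le Ch .
\]
\end{proposition}

\begin{proof}
By symmetry and a union bound, we may suppose that $u$ is the bounded solution. For $h'\in[h,1]$, set
\[
\tilde u=(u-\bar u)/h',\qquad\tilde\xi=(\xi^\eps-\bar\xi^{\bar\eps})/h' .
\]
Write two copies of \eqref{eq:main} in the variables $(u,\tilde u)$ and $(\xi^\eps,\tilde\xi)$. The result is again a system of the form \eqref{eq:main}. Its leading coefficient is
\[
\begin{pmatrix}A(u)&0\\[2pt] \big(A(u)-A(u-h'\tilde u)\big)/h'&\ A(u-h'\tilde u)\end{pmatrix}.
\]
This is block triangular, hence Petrovsky parabolic. All coefficients are smooth in $(u,\tilde u,h')$ up to $h'=0$, where parabolicity still holds. By Lemma~\ref{lem:noise}, the noise is regular with uniform constants. So Corollary~\ref{cor:R} and Theorem~\ref{thm:apriori} apply with $H_0=H+1$. The constants $H_1$ and $c_1$, and the moment bounds on the variable $R=R(h')$, do not depend on $\eps,\bar\eps,h'$. By Remark~\ref{rem:equiv}, the renormalised version of this system is exactly the one solved by $(u,\tilde u)$.

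Let $I$ be a large integer, and set $h_i=H_1^ih$ and $C=H_1^I$. By Markov's inequality with a high moment, the event
\[
T/I\le c_1R(h_i)^{-2/(\beta-\eta)}\qquad\text{for all }0\le i<I
\]
has probability $1-O(1/I)$. We fix $I$ so that this is at least $(1+p)/2$, and work on that event.

Suppose that $t_i=iT/I\le T'$ and $\|u(t_i)-\bar u(t_i)\|_\eta\le h_i$. With $h'=h_i$, the pair $(u,\tilde u)$ has norm at most $H+1$ at time $t_i$. By Theorem~\ref{thm:apriori}, both solutions exist on $[t_i,t_{i+1}]$ and differ there by at most $H_1h_i=h_{i+1}$. The claim follows by induction on $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\eps_i\downarrow0$ so fast that, with probability at least $1-2^{-i}$, the conclusion of Proposition~\ref{prop:stable} holds for $u^{\eps_i}$ and $u^{\eps_{i+1}}$, with $T=H=i$ and with the bound $2^{-i}$. By the Borel--Cantelli lemma, it holds almost surely for all $i\ge i_0$, for some random $i_0$.

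Suppose that, for some $i\ge i_0$, the solution $u^{\eps_i}$ exists and is bounded by $i-2$ on $[0,T']$, where $T'\le i$. Then all later solutions exist on $[0,T']$ and form a Cauchy sequence in $C([0,T'],C^\eta)$. Let $T_*$ be the supremum of all such $T'$, and let $u$ be the limit on $[0,T_*)$. Taking $i$ large shows that $T_*>0$.

Suppose that $T_*<\infty$ and that $u$ is bounded by $H$. Fix $i\ge i_0$ with $i>H+T_*+5$. For $T'<T_*$ and $i'$ large, $u^{\eps_{i'}}$ is bounded by $H+1$ on $[0,T']$. Descending from $i'$ to $i$ shows that $u^{\eps_i}$ is bounded by $H+2$ there, and hence on $[0,T_*)$. By Theorem~\ref{thm:apriori} and continuity, it extends slightly beyond $T_*$ with bound $H+3$. This contradicts the definition of $T_*$. In particular, the time $\tau$ of the theorem satisfies $\tau<T_*$.

Now take any mollifier and any approximation of $u_0$. Apply Proposition~\ref{prop:stable} to the corresponding $u^\eps$ and to $u^{\eps_i}$, with bound $H+1$ and $T'=\tau$. Letting $i\to\infty$ and then $\eps\to0$ proves the first two statements.

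For the third statement, fix integers $T$ and $H_0$, and let $R^{\eps}$ be the variable of Corollary~\ref{cor:R} for $\xi^\eps$. By Fatou's lemma, $R^{\eps_i}$ is almost surely bounded along a random subsequence. Consider a compact time interval in $[0,T\wedge T_*)$ on which $\|u(t)\|_\eta<H_0$. Along the subsequence, Theorem~\ref{thm:apriori} bounds $[u^{\eps_i}]_\eta$ on that interval. Hence \eqref{eq:interior} holds with $\delta_n\lesssim2^{-n\eta}$, uniformly along the subsequence. Its left-hand side, tested against a fixed function, converges as $i\to\infty$. Undoing the rescaling gives the bound $O(\lambda^{2\eta-2})$.
\end{proof}

\end{document}
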